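\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\pmod}[1]{\,(\mathrm{mod}\,#1)}
\newcommand{\eps}{\varepsilon}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sums}{\sideset{}{^*}\sum}

\title[Primes in progressions beyond the square-root barrier]{Primes in short intervals and arithmetic progressions beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Thorner and Zaman counted the primes $p\equiv a\pmod q$ in $(x-h,x]$ when $h/\varphi(q)\geq x^{\theta+\eps}$, with $\theta=7/12$ in the absence of an exceptional zero. The recent proof of the generalized Riemann hypothesis gives $\theta=1/2$. We go below $1/2$ for almost all moduli. For every interval of length $h=x^{\vartheta}$ with $3/5<\vartheta<20/33$, we prove the asymptotic formula with a power saving, in all reduced classes at once, with an exponent $\theta<1/2$ that can be as small as $154/309$. The moduli need not factor. The proof uses the dispersion method, Weil's bound, and an additional saving in the dual sum.
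\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Main result}
For $4\leq h\leq x$ and coprime integers $a$ and $q\geq1$, put
\[
\Delta(x,h;q,a)=\sum_{\substack{x-h<p\leq x\\ p\equiv a\pmod q}}\log p-\frac{h}{\varphi(q)}.
\]
We ask how small $h/\varphi(q)$ can be in a proof that $\Delta(x,h;q,a)=o(h/\varphi(q))$. Thorner and Zaman \cite[Thm 1.1]{TZ} proved this when $h/\varphi(q)\geq x^{\theta+\eps}$ and $\log q=o(\log x)$, with $\theta=7/12$ if there is no exceptional zero. If there is one, they obtain a modified main term and a larger $\theta$.

In November 2026, Alp\"oge and Claude \cite{AC} gave a formally verified proof of the generalized Riemann hypothesis (GRH) for Dirichlet $L$-functions; see \cite{Banks,Liu} for written accounts. By \cite[Ch.~20]{Dav}, it follows that
\begin{equation}\label{eq:GRH}
\Delta(x,h;q,a)\ll\sqrt{x}(\log x)^2\qquad(q\leq x).
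\end{equation}
So $\theta=1/2$ is now admissible for every modulus. A smaller exponent needs cancellation among the contributions of different zeros. We obtain one for almost all moduli in a range of $h$.

\begin{theorem}\label{thm:main}
Let $4\leq h\leq x$, write $h=x^{\vartheta}$, and define
\[
\theta=\min\Big\{\frac12,\ \max\Big\{1-\frac{5\vartheta}{6},\ \frac{22+33\vartheta}{84}\Big\}\Big\}.
\]
For every $\eps>0$ there is a constant $c=c(\eps)>0$ such that if $1\leq Q\leq h/x^{\theta+\eps}$, then
\[
\sum_{q\leq Q}\ \max_{(a,q)=1}|\Delta(x,h;q,a)|\ll_{\eps}hx^{-c}.
\]
\end{theorem}

We have $\theta<1/2$ exactly when $3/5<\vartheta<20/33$. For other $\vartheta$, the theorem follows from \eqref{eq:GRH}. The least value is $\theta=154/309$, attained at $\vartheta=62/103$. There is no average over $x$ or $a$, and no condition on the factorization of $q$.

A modulus $q\leq Q$ for which the relative error exceeds $x^{-c/2}$ contributes at least $hx^{-c/2}/Q$ to the sum. This gives the following form of the result.

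\begin{corollary}\label{cor:main}
In the setting of Theorem \ref{thm:main}, all but $O_\eps(Qx^{-c/2})$ of the moduli $q\leq Q$ satisfy
\[
\sum_{\substack{x-h<p\leq x\\ p\equiv a\pmod q}}\log p=\frac{h}{\varphi(q)}\big(1+O(x^{-c/2})\big)\qquad\text{for every $a$ coprime to $q$.}
\]
In particular, this holds for almost all prime moduli $q\leq Q$.
\end{corollary}

For example, if $h=x^{62/103}$, then \eqref{eq:GRH} reaches moduli up to about $x^{21/206}$, whereas Corollary \ref{cor:main} reaches $x^{32/309-\eps}$.

\begin{remark}
One would most like to have $\theta<1/2$ for every $q$ and every $h$, and one expects that $\theta=0$ is admissible. We do not prove this. The case $q=1$ would already imply Legendre's conjecture for all large squares. Our improvement on \eqref{eq:GRH} allows exceptional moduli, and it is confined to $3/5<\vartheta<20/33$.
\end{remark}

\begin{remark}\label{rem:noGRH}
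We use GRH only for characters of conductor below $hx^{-1/2}$. If $3/5+\eps\leq\vartheta\leq20/33$, then without GRH our proof gives Theorem \ref{thm:main} with $x^{-c}$ replaced by $(\log x)^{-A}$, for any fixed $A$. See the end of Section \ref{sec:main}.
\end{remark}

\subsection{Connections with earlier results}
Before GRH, the zero density estimate of Chen, Gupta, and Li \cite{CGL}, which builds on Guth and Maynard \cite{GM}, combined with the zero-free half-plane of \cite{OAI} to give $\theta=4/7$ for all moduli. Perelli, Pintz, and Salerno \cite{PPS} had reached $\theta=1/2$ on average over $q$ for $\vartheta>3/5$. The recent explicit consequences of GRH due to Dudek and Lee \cite{DL} require $h/\varphi(q)\gg\sqrt{x}\log x$.

For long intervals, the square-root barrier has been passed on average over $q$. Bombieri, Friedlander, and Iwaniec \cite{BFI} treat a fixed residue class. Zhang \cite{Zhang} and Polymath \cite{Poly} treat smooth moduli, with classes that come from a single integer. Maynard \cite{May} allows the maximum over $a$ for moduli with a factor of convenient size; in his completely uniform estimate, the relative error at level $x^{1/2+\delta}$ is $O(\delta)+o(1)$. We know of no earlier asymptotic in short intervals with $\theta<1/2$ that holds in all reduced classes.

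Our framework is that of \cite{Zhang,Poly,May}, with the short interval playing the part of a fixed factor of size $x/h$ in the modulus. We take the combinatorial decomposition from \cite{HB,Poly}. Our treatment of three smooth variables follows the strategy of \cite{FI,Zhang,Poly}. For bilinear sums we use Linnik's dispersion method and a second application of Cauchy--Schwarz, as in \cite{Zhang,May}.

These ideas alone just fail. The decomposition needs $\vartheta>3/5$, because of products of five factors of size $x^{1/5}$, while Weil's bound handles the bilinear sums only for $\vartheta<3/5$. The new step, in Section \ref{sec:large}, is a further power saving in the dual sum, which makes the two ranges overlap.

\subsection*{Organization}
In Section \ref{sec:main}, we state two estimates for multilinear sums (Theorems \ref{thm:II} and \ref{thm:III}) and deduce Theorem \ref{thm:main}. We prove Theorem \ref{thm:III} in Section \ref{sec:III} and Theorem \ref{thm:II} in Section \ref{sec:II}.

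\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

If $\theta+\eps/2\geq1/2$, then the theorem follows from \eqref{eq:GRH}. We therefore assume that $\delta:=1/2-\theta-\eps/2$ is positive, and we put $\sigma=\vartheta-1/2$. Then $Q\leq x^{\sigma+\delta}$, and the definition of $\theta$ gives
\begin{equation}\label{eq:par}
12\delta+6\eps\leq10\sigma-1,\qquad 66\sigma+168\delta+84\eps\leq7.
\end{equation}
In particular, $1/10<\sigma<7/66$ and $\delta+\eps/2\leq1/618$.

Let $\eta>0$ be sufficiently small in terms of $\eps$, and let $x$ be large. Implied constants may depend on $\eps$ and $\eta$. We write $A\lessapprox B$ if $A\ll x^{O(\eta)}B$ with an absolute constant in the exponent, and $A\approx B$ if $A\lessapprox B\lessapprox A$. Terms are \emph{negligible} if their total is $O(x^{-100})$. As usual, $e(y)=e^{2\pi iy}$ and $\tau$ is the divisor function.

Fix a smooth function $W\geq0$, supported in $[-1,1]$, with $\sum_{j\in\mathbb{Z}}W(y-j)=1$. For $x/2\leq x_0\leq x$, put
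\[
H=hx^{-\eta},\qquad T=x/H\approx x^{1/2-\sigma},\qquad w(y)=W((y-x_0)/H).
\]
For $(a,q)=1$, define
\[
r_{q,a}(n)=\frac{1}{\varphi(q)}\sums_{\chi\pmod q}\chi(n)\overline{\chi}(a),
\]
where the star restricts to primitive characters. This function is real, and $r_{uv,a}=r_{u,a}r_{v,a}$ for coprime $u$ and $v$. Let $G(\chi)$ denote the Gauss sum.

\begin{lemma}\label{lem:weil}
We have $\sum_{b\pmod q}|r_{q,a}(b)|\leq\tau(q)$. For all integers $b,k,\ell$,
\begin{align}
\Big|\frac1{\varphi(q)}\sums_{\chi\pmod q}\overline\chi(b)G(\chi)^2\Big|&\leq\tau(q)^2q^{1/2},\label{eq:weil1}\\
\Big|\frac1{q^2}\sum_{m,n\pmod q}r_{q,a}(mn)e\Big(\frac{km+\ell n}{q}\Big)\Big|&\leq\tau(q)^2q^{-3/2}.\label{eq:weil2}
\end{align}
\end{lemma}

\begin{proof}
For $(n,q)=1$, we have $r_{q,a}(n)=\sum_{d\mid(q,n-a)}\mu(q/d)\varphi(d)/\varphi(q)$, which gives the first claim. In \eqref{eq:weil1} we may assume that $(b,q)=1$. The expression is then $\sum_{n\pmod q}r_{q,b}(n)S(1,n;q)$, and Weil's bound $|S(1,n;q)|\leq\tau(q)q^{1/2}$ for Kloosterman sums \cite[Cor.~11.12]{IK} applies. Since $\sum_{m}\chi(m)e(km/q)=\overline\chi(k)G(\chi)$ for primitive $\chi$, \eqref{eq:weil2} follows from \eqref{eq:weil1} with $b=ak\ell$.
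\end{proof}

Now let $x^{\sigma-2\eta}\leq D\leq x^{\sigma+\delta}$. Let $\mathcal{Q}$ be a set of integers in $(D,2D]$, each with squarefull part at most $x^\eta$. For each $q\in\mathcal Q$, choose a reduced class $a_q$ and a sign $c_q$, and put
\[
r_q=r_{q,a_q},\qquad r=\sum_{q\in\mathcal Q}c_qr_q.
\]
The next two theorems are uniform in these choices, and they do not depend on GRH.

\begin{theorem}\label{thm:II}
Let $MN\asymp x$ and $x^{1/2-\sigma+\eps/2}\ll N\ll x^{1/2}$. If $\alpha_m,\beta_n\lessapprox1$ are supported on $m\asymp M$ and $n\asymp N$, then
\[
\sum_{m,n}\alpha_m\beta_n\,r(mn)w(mn)\lessapprox Hx^{-\eps/12}.
\]
\end{theorem}

\begin{theorem}\label{thm:III}
Let $MN_1N_2N_3\asymp x$, where $1\ll M\ll x^{1/4-3\sigma/2+3\eps/4}$ and $N_i\gg x^{1/5}$. Let $\alpha_m\lessapprox1$ be supported on $m\asymp M$. Let $\psi_1,\psi_2,\psi_3$ be smooth and supported in $[1/2,2]$, with $\psi_i^{(j)}\ll_j\log x$. Then
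\[
\sum_{m,n_1,n_2,n_3}\alpha_m\prod_{i=1}^3\psi_i\Big(\frac{n_i}{N_i}\Big)\,r(mn_1n_2n_3)w(mn_1n_2n_3)\lessapprox Hx^{-\eps/12}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The weights $w$ with $x_0=x-jH$ and $1\leq j\leq h/H-1$ sum to the indicator function of $(x-h,x]$, except on two intervals of length $O(H)$. Estimated trivially, these intervals and the proper prime powers contribute $O(H\log^2x)$ to the sum over $q$. Hence it suffices to show, for each $w$, that
\begin{equation}\label{eq:smooth}
\sum_{q\leq Q}\max_{(a,q)=1}\Big|\sum_{n\equiv a\pmod q}\Lambda(n)w(n)-\frac1{\varphi(q)}\int w\Big|\ll Hx^{-\eta/3}.
\end{equation}

For $(n,q)=1$, the indicator function of $n\equiv a\pmod q$ equals $\sum_{d\mid q}\frac{\varphi(d)}{\varphi(q)}r_{d,a}(n)$. Also, $\sum_{q\leq Q,\,d\mid q}\varphi(d)/\varphi(q)\ll\log x$. So the left side of \eqref{eq:smooth} is
\[
\ll Q\log^2x+\log x\sum_{d\leq Q}R_d,\qquad R_d=\max_{(a,d)=1}\Big|\sum_n\Lambda(n)r_{d,a}(n)w(n)-\mathbf 1_{d=1}\int w\Big|.
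\]
GRH and partial summation give $R_d\ll\sqrt x\log^2x$, so
\begin{equation}\label{eq:small}
\sum_{d\leq x^{\sigma-2\eta}}R_d\ll Hx^{-\eta}\log^2x.
\end{equation}
Lemma \ref{lem:weil} gives $R_d\ll\tau(d)H(\log x)/d$. Thus the $d$ whose squarefull part exceeds $x^\eta$ contribute $Hx^{-\eta/2+o(1)}$. After a dyadic subdivision of the remaining $d$, it is enough to prove that
\begin{equation}\label{eq:goal}
\sum_n\Lambda(n)r(n)w(n)\lessapprox Hx^{-\eps/12}.
\end{equation}

Heath-Brown's identity \cite{HB} states that on $[1,2x]$,
\[
\Lambda=\sum_{j=1}^{10}(-1)^{j-1}\binom{10}{j}\mu_0^{*j}*1^{*(j-1)}*\log,\qquad \mu_0=\mu\mathbf 1_{[1,(2x)^{1/10}]}.
\]
We insert smooth dyadic partitions of unity. This replaces $\Lambda$ in \eqref{eq:goal} by $O(\log^{20}x)$ convolutions of at most $20$ functions $f_i\ll\log x$. Each $f_i$ is supported on $n\asymp N_i$, where $N_i\geq1$ and $X:=\prod N_i\asymp x$. Either $N_i\ll x^{1/10}$, or $f_i(n)=\psi_i(n/N_i)$ with $\psi_i$ as in Theorem \ref{thm:III}.

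Write $N_i=X^{t_i}$ and $\sigma'=\sigma-\eps/2$. Since $1/10<\sigma'<1/2$ and $\sum t_i=1$, the combinatorial lemma \cite[Lem.~3.1]{Poly} shows that one of the following holds.
\begin{enumerate}
\item Some $t_i$ is at least $1/2+\sigma'$.
\item Some subsum of the $t_i$ lies in $(1/2-\sigma',1/2]$.
\item There are three $t_i$, each at least $2\sigma'$, whose pairwise sums are at least $1/2+\sigma'$.
\end{enumerate}
In the first case, apply Poisson summation modulo $q$ to the $i$th variable. The zero frequency vanishes because $r_q$ has mean zero. The other frequencies are negligible because $DT/N_i\lessapprox x^{\delta-\sigma'}$. In the second case, Theorem \ref{thm:II} applies. In the third case, the three exponents sum to at least $3/4+3\sigma'/2$, so Theorem \ref{thm:III} applies. This proves \eqref{eq:goal}.
\end{proof}

To justify Remark \ref{rem:noGRH}, we use the theorem of \cite{PPS}. If $y\geq x^{3/5+\eps'}$ with $\eps'>0$ fixed, it bounds the sum over $d\leq yx^{-1/2-\eps'}$ of the largest error modulo $d$, over all reduced classes and all intervals of length at most $y$ near $x$, by $O(y(\log x)^{-A})$. This settles the case $\theta+\eps/2\geq1/2$. It also replaces \eqref{eq:small}: by Lemma \ref{lem:weil}, $R_d$ is at most $O(\tau(d))$ times the largest error modulo $d$ with $y=2H$, and Cauchy--Schwarz with the trivial bound removes the factor $\tau(d)$.

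In the remaining sections we use the stationary phase method in the form \cite[Lem.~3.1 and Main Theorem]{KPY}, in which the amplitude of the main term is again smooth in all parameters. We also use the following consequence of the second derivative test and integration by parts. Let $V$ be supported in an interval of length $O(1)$, with $V^{(j)}\ll_j1$. Suppose that $|\Psi''|\asymp F$ and $\Psi^{(j)}\ll_jF$ for $j\geq1$ on that interval. Then
\begin{equation}\label{eq:osc}
\int V(y)e(\Psi(y)-\xi y)\,dy\ll_A\min\Big\{(1+F)^{-1/2},\ \Big(\frac{1+F}{|\xi|}\Big)^A\Big\}\qquad(A\geq1).
\end{equation}

\section{Three smooth variables: Proof of Theorem \ref{thm:III}}\label{sec:III}

Let $\mathcal S$ be the sum in the theorem. We may assume that $(m,q)=1$ in each term. Put
\[
\cK_q(n)=\frac1{q\varphi(q)}\sums_{\chi\pmod q}\overline\chi(n)G(\chi)^3.
\]
By orthogonality, $\cK_q$ has mean square at most $1$. For coprime $u$ and $v$, we have $\cK_{uv}(n)=\cK_u(\bar v^3n)\cK_v(\bar u^3n)$. By \eqref{eq:weil1}, the Fourier coefficients of $\cK_v$ satisfy
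\begin{equation}\label{eq:Khat}
\Big|\frac1v\sum_{n\pmod v}\cK_v(n)e\Big(\frac{jn}v\Big)\Big|=\Big|\frac1{v\varphi(v)}\sums_{\chi\pmod v}\chi(-j)G(\chi)^2\Big|\leq\tau(v)^2v^{-1/2}.
\end{equation}

Apply Poisson summation modulo $q$ to $n_1,n_2,n_3$, with dual variables $\ell_1,\ell_2,\ell_3$, and put $\ell=\ell_1\ell_2\ell_3$. The normalized complete sum is $q^{-2}\cK_q(a_q\bar m\ell)$, which vanishes if $\ell=0$. Write $A_i=\ell_iN_i/q$. The integral is negligible unless all $A_i\lessapprox T$. In terms of $z=mn_1n_2n_3$ and $\rho=z/(mN_1N_2N_3)$, it equals
\[
\frac1m\int w(z)\iint\psi_1(y_1)\psi_2(y_2)\psi_3\Big(\frac{\rho}{y_1y_2}\Big)e\Big(-A_1y_1-A_2y_2-\frac{A_3\rho}{y_1y_2}\Big)\frac{dy_1\,dy_2}{y_1y_2}\,dz.
\]

If $\ell\neq0$, then $|A_i|\geq x^{1/20}$. So the inner double integral is negligible unless the $A_i$ have a common sign and a common order of magnitude $S\lessapprox T$. We localize $S$ by a smooth dyadic partition of unity. The phase has one critical point, which is nondegenerate. Up to a negligible error, the double integral is therefore
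\[
S^{-1}V(A_1/S,A_2/S,A_3/S,\rho)\,e\big(-3(z\ell/m)^{1/3}/q\big),
\]
where $V$ is smooth, is supported where each argument has absolute value $\asymp1$, and has derivatives $\lessapprox 1$.

We separate the variables in $V$ by Mellin inversion and use the divisor bound for $\ell$. For some $S\lessapprox T$, some $z\asymp x$, some choice of sign, and some $\alpha_{m,q}\lessapprox1$, this gives
\[
\mathcal S\lessapprox\frac{H}{MD^2S}\sum_{\ell\asymp L}\Big|\sum_{m,q}\alpha_{m,q}\cK_q(\pm a_q\bar m\ell)\,e\big(\mp3(z\ell/m)^{1/3}/q\big)\Big|+x^{-100},\qquad L=\frac{D^3S^3M}{x}.
\]
Apply Cauchy--Schwarz in $\ell$, with a smooth majorant $\phi(\ell/L)$ supported on $\ell\asymp L$. For each $m,m',q,q'$ we obtain a sum
\begin{equation}\label{eq:corr}
\sum_\ell\phi(\ell/L)\,\cK_q(b\ell)\overline{\cK_{q'}(b'\ell)}\,e\big(\pm F(\ell/L)^{1/3}\big),\qquad F=3(zL)^{1/3}\Big(\frac1{q'm'^{1/3}}-\frac1{qm^{1/3}}\Big),
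\end{equation}
where $(b,q)=(b',q')=1$ and $F\ll S$.

Write $q=uv$ and $q'=u'v'$, where $u$ and $u'$ collect the primes dividing $(q,q')$. Then $u,u'\leq x^\eta(q,q')$. We use \eqref{eq:Khat} modulo $v$ and $v'$, and Cauchy--Schwarz modulo $[u,u']$. This shows that all Fourier coefficients of $\cK_q(b\ell)\overline{\cK_{q'}(b'\ell)}$ are $\lessapprox(q,q')/D$. By Poisson summation modulo $[q,q']$ and \eqref{eq:osc}, the sum \eqref{eq:corr} is
\[
\lessapprox\frac{(q,q')}{D}\cdot\frac{L}{(1+|F|)^{1/2}}\Big(1+\frac{[q,q'](1+|F|)}{L}\Big)\lessapprox\frac{(q,q')L}{D(1+|F|)^{1/2}}+DS^{1/2}.
\]

Since $\partial F/\partial m\asymp S/M$, we have $\sum_m(1+|F|)^{-1/2}\ll1+MS^{-1/2}$. Also, $\sum_{q,q'}(q,q')\lessapprox D^2$. Therefore, apart from a negligible error,
\begin{align*}
\frac{|\mathcal S|^2}{H^2}&\lessapprox\frac{L}{M^2D^4S^2}\Big(DML\big(1+MS^{-1/2}\big)+D^3M^2S^{1/2}\Big)\\
&=\frac{D^3S^4M}{x^2}\big(1+MS^{-1/2}\big)+\frac{D^2S^{3/2}M}{x}.
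\end{align*}
The right side increases with $S$, and $M\leq T^{1/2}$. So it is
\[
\lessapprox Mx^{3\delta-\sigma}+Mx^{\sigma/2+2\delta-1/4}\ll x^{-3\eps/4},
\]
by the bound for $M$ and the first inequality in \eqref{eq:par}. This proves Theorem \ref{thm:III}.\qed

\section{A bilinear estimate: Proof of Theorem \ref{thm:II}}\label{sec:II}

\subsection{Reduction to a dual sum}
Let $B$ be the sum in the theorem. Fix a smooth $\phi\geq0$, compactly supported in $(0,\infty)$, such that $\phi(m/M)\geq1$ on the support of $\alpha$ and $\phi(n/N)\geq1$ on the support of $\beta$. By Cauchy--Schwarz,
\[
|B|^2\lessapprox M\sum_m\phi\Big(\frac mM\Big)\Big|\sum_{q\in\mathcal Q}c_q\sum_n\beta_nr_q(mn)w(mn)\Big|^2.
\]
Expand the square, and call the two moduli $q_1$ and $q_3$. Lemma \ref{lem:weil} and the divisor bound give
\[
\sum_n|r_q(mn)|w(mn)\lessapprox1+\frac{N}{TD},\qquad\sum_{m,n}|r_q(mn)|w(mn)\lessapprox\frac HD.
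\]
So the terms with $q_1=q_3$ contribute $\lessapprox H^2(T/N+1/D)\lessapprox H^2x^{-\eps/2}$.

In the other terms, the two variables $n$ and $n'$ satisfy $n-n'\ll N/T$, so there are $O(N^2/T)$ pairs $(n,n')$. A second application of Cauchy--Schwarz, over these pairs, gives
\begin{equation}\label{eq:B4}
|B|^4\lessapprox H^4x^{-\eps}+\frac{x^2}{T}\sum_{\bq}\Big|\sum_{m,m',n,n'}r_{q_1}(mn)r_{q_2}(m'n)r_{q_3}(mn')r_{q_4}(m'n')\,\Phi(m,m',n,n')\Big|.
\end{equation}
Here $\bq=(q_1,q_2,q_3,q_4)\in\mathcal Q^4$ satisfies $q_1\neq q_3$ and $q_2\neq q_4$, and
\[
\Phi=\phi\Big(\frac mM\Big)\phi\Big(\frac{m'}M\Big)\phi\Big(\frac nN\Big)\phi\Big(\frac{n'}N\Big)w(mn)w(m'n)w(mn')w(m'n').
\]

Apply Poisson summation in all four variables, with frequencies
\[
\boldsymbol\xi=\Big(\frac{k}{q_1q_3},\ \frac{k'}{q_2q_4},\ \frac{\ell}{q_1q_2},\ \frac{\ell'}{q_3q_4}\Big).
\]
The inner sum in \eqref{eq:B4} becomes $\sum\fS\,\widehat\Phi(\boldsymbol\xi)$, where $\fS=\fS(\bq;k,k',\ell,\ell')$ is the mean value of
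\[
r_{q_1}(mn)r_{q_2}(m'n)r_{q_3}(mn')r_{q_4}(m'n')\,e\big(\boldsymbol\xi\cdot(m,m',n,n')\big)
\]
over complete residue systems. By integration by parts, we may restrict to
\[
|k|,|k'|\leq K:=x^\eta D^2T/M,\qquad|\ell|,|\ell'|\leq L:=x^\eta D^2T/N.
\]
Put $L_0=D^2T/\sqrt x$. Then
\begin{equation}\label{eq:sizes}
K\ll L,\qquad KL\approx L_0^2,\qquad D\lessapprox L_0\ll L\lessapprox D^2,\qquad L_0\lessapprox x^{\sigma+2\delta}.
\end{equation}

In $\widehat\Phi$, substitute $n=Ny$, $n'=\nu n$, $m=z/n$, and $m'=z'/n$. This gives
\[
\widehat\Phi(\boldsymbol\xi)=\iiint w(z)w(z')w(\nu z)w(\nu z')J(t,s)\,dz\,dz'\,d\nu,
\]
where
\[
J(t,s)=\int\phi_1(y)e\Big(-\frac ty-sy\Big)dy,\qquad t=\frac{zk}{Nq_1q_3}+\frac{z'k'}{Nq_2q_4},\qquad s=\frac{N\ell}{q_1q_2}+\frac{\nu N\ell'}{q_3q_4}.
\]
The function $\phi_1$ depends only on $z,z',\nu$. It has bounded derivatives and is supported on $y\asymp1$. The integral is over $z,z'=x_0+O(H)$ and $\nu=1+O(1/T)$, a region of volume $O(H^2/T)$. Since $(x^2/T)(H^2/T)=H^4$, it suffices to prove that for fixed $z,z',\nu$,
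\begin{equation}\label{eq:dual}
\sum_{\bq}\Big|\sum_{k,k',\ell,\ell'}\fS\,J(t,s)\Big|\lessapprox x^{-\eps/3}.
\end{equation}

\subsection{The complete sums}
Write $g_{ij}=(q_i,q_j)$, and call $q_i$ and $q_j$ \emph{adjacent} if $ij\in\{12,24,34,13\}$. Put $\omega=g_{12}g_{24}g_{34}g_{13}$.

\begin{lemma}\label{lem:S}
The sum $\fS$ vanishes unless $g_{13}\mid k$, $g_{24}\mid k'$, $g_{12}\mid\ell$, $g_{34}\mid\ell'$, and $kk'\neq0$. If $q_1\neq q_2$ and $q_3\neq q_4$, then it also vanishes unless $\ell\ell'\neq0$. For fixed $\bq,k,k'$, we can write
\[
\fS=\sum_ie_i\kappa_i(\ell)\kappa_i'(\ell'),\qquad\text{with}\quad|\kappa_i|,|\kappa_i'|\leq1\quad\text{and}\quad\sum_i|e_i|\lessapprox\omega D^{-6}.
\]
\end{lemma}

\begin{proof}
The product of the four functions $r_{q_i}$ has period $[q_1,q_3]$ in $m$. Its mean in $m$ is zero when $q_1\neq q_3$, because primitive characters to distinct moduli are orthogonal. The other three variables are alike, and this proves the vanishing statements.

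For a function of $(\ell,\ell')$, let $\|\cdot\|$ be the infimum of $\sum|e_i|$ over representations of the stated shape. This norm is submultiplicative. By the Chinese remainder theorem, $\fS=\prod_p\fS_p$, where $\fS_p$ is formed from the $p$-parts $q_{i,p}$ of the moduli and the $p$-primary parts of the frequencies. Since $\fS_p$ is an average of products of characters, $\|\fS_p\|$ is at most the mean of the product of the four factors $|r_{q_{i,p},a_{q_i}}|$. There are three cases for a prime $p\mid q_1q_2q_3q_4$.

If $p\nmid\omega$, then $p$ divides one modulus or two nonadjacent moduli. So $\fS_p$ is a product of one or two sums of the form \eqref{eq:weil2}, each involving only one of $\ell$ and $\ell'$. Hence $\|\fS_p\|\leq\prod_i\tau(q_{i,p})^2q_{i,p}^{-3/2}$.

Next, suppose that $p\mid\omega$, that $p$ divides exactly $j$ of the moduli, and that $p^2$ divides none. We have $|r_{p,a}|\leq1$, and the mean of $|r_{p,a}|$ is at most $2/p$. Averaging out one variable at a time gives $\|\fS_p\|\leq(2/p)^{\min(j,3)}$. For $j=2,3,4$, the $p$-part $\omega_p$ of $\omega$ is $p,p^2,p^4$ respectively. Hence $\|\fS_p\|\leq8\omega_pp^{-3j/2}$.

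Each remaining prime divides the squarefull part of some $q_i$. For these primes we use $\|\fS_p\|\leq\prod_i\tau(q_{i,p})$. Their total contribution to $q_1q_2q_3q_4$ is at most $x^{16\eta}$. Multiplying the local bounds proves the lemma.
\end{proof}

Since $\sum_{q'\leq2D}(q,q')\leq2D\tau(q)$, any product of at most three of the four factors of $\omega$ has sum $\lessapprox D^4$ over $\bq$. The arithmetic--geometric mean inequality then gives
\begin{equation}\label{eq:gcd}
\sum_\bq g_{12}g_{34}\lessapprox D^4,\qquad\sum_\bq\omega^{3/4}\lessapprox D^4.
\end{equation}

Typically $J\ll T^{-1/2}$, so estimating \eqref{eq:dual} term by term leads to the quantity
\begin{equation}\label{eq:E}
\cE:=L_0^4D^{-2}T^{-1/2}=D^6T^{7/2}x^{-2}\lessapprox x^{5\sigma/2+6\delta-1/4}\leq x^{\sigma/7}\leq x^{1/66}.
\end{equation}
Here we used \eqref{eq:par}. As $\sigma>1/10$, the exponent $5\sigma/2+6\delta-1/4$ is positive, and we need additional cancellation.

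\subsection{Small and intermediate frequencies}
We split \eqref{eq:dual} by a smooth partition of unity in $s$. One piece $\Sigma_0$ is supported on $|s|\leq2S$ with $S=x^{1/100}$. The other $O(\log x)$ pieces $\Sigma_S$ are supported on $S/2\leq\pm s\leq2S$, with $x^{1/100}\leq S\lessapprox T$. In $\Sigma_0$ we have $J\ll1$, and $J$ is negligible unless $t\ll S$. In $\Sigma_S$ we have $J\ll S^{-1/2}$, and $J$ is negligible unless $t/s$ is positive and $\asymp1$. Put $\lambda=S/T$.

For fixed $\bq$, let $\cN_1$ count the pairs $(k,k')$ with $kk'\neq0$ and $t\ll S$, and let $\cN_2$ count the pairs $(\ell,\ell')$ with $s\ll S$. In both counts we impose the divisibility conditions of Lemma \ref{lem:S}. There are $O(K/g_{13})$ choices for $k$, and then $O(1+K\lambda/g_{24})$ choices for $k'$. We may also choose $k'$ first. The same argument applies to $(\ell,\ell')$, zero values included, because $g_{ij}\leq2D\lessapprox L$. Hence
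\begin{equation}\label{eq:counts}
\cN_1\ll\frac{K(1+K\lambda)}{(g_{13}g_{24})^{1/2}},\qquad\cN_2\lessapprox\frac{L(1+L\lambda)}{(g_{12}g_{34})^{1/2}}.
\end{equation}

We may assume that $K\geq1$, so that $(1+K\lambda)(1+L\lambda)\lessapprox1+KL\lambda$. Lemma \ref{lem:S}, \eqref{eq:gcd}, and \eqref{eq:counts} give
\[
\Sigma_S\lessapprox D^{-2}S^{-1/2}KL(1+KL\lambda)\lessapprox x^{2\delta}S^{-1/2}+\cE\lambda^{1/2}.
\]
If $S\leq Tx^{-1/30}$, then this is $\lessapprox x^{1/309-1/200}+x^{1/66-1/60}\ll x^{-1/660}$. That suffices for \eqref{eq:dual}, since $\eps\leq1/309$.

In $\Sigma_0$ we have $L\lambda\leq1$. By \eqref{eq:gcd} and \eqref{eq:counts}, the $\bq$ with $\omega>x^{1/20}$ contribute
\[
\lessapprox D^{-6}KL\sum_{\omega>x^{1/20}}\omega^{1/2}\lessapprox x^{2\delta-1/80}.
\]
For the other $\bq$, adjacent moduli are distinct, so $\ell\ell'\neq0$. The condition $s\ll S$ says that $\ell q_3q_4+\nu\ell'q_1q_2\ll SD^4/N$. If we choose $\ell',q_1,q_2$ first, then the divisor bound shows that there are $\lessapprox LD^2(1+SD^4/N)$ choices for $(\bq,\ell,\ell')$. By \eqref{eq:sizes}, these terms contribute
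\[
\lessapprox x^{1/20}D^{-4}K^2L\Big(1+\frac{SD^4}N\Big)\lessapprox x^{1/20}\big(L_0^3D^{-4}+S\cE T^{-1/2}\big).
\]
Since $L_0^3D^{-4}\lessapprox x^{2\delta-\sigma}$, this is $\ll x^{-1/25}$. So $\Sigma_0$ is also acceptable.

\subsection{Large frequencies}\label{sec:large}
It remains to bound $\Sigma_S$ when $x^{-1/30}\leq\lambda\lessapprox1$. By symmetry, we may take $s>0$. By stationary phase, we may replace the localized $J(t,s)$ by $S^{-1/2}f(s)$, where
\[
f(s)=V(s/S)e(-2\sqrt{ts}),\qquad t\asymp S.
\]
Here $V$ depends on $t$, is supported in $[1/2,2]$, and has uniformly bounded derivatives. Write $s=\gamma\ell+\gamma'\ell'$, with $\gamma=N/(q_1q_2)$ and $\gamma'=\nu N/(q_3q_4)$. By Lemma \ref{lem:S}, for each $\bq,k,k'$ we must bound sums
\[
Z=\sum_{\ell,\ell'}\kappa(\ell)\kappa'(\ell')f(\gamma\ell+\gamma'\ell'),
\]
where $|\kappa|,|\kappa'|\leq1$ are supported on the multiples of $g_{12}$ and of $g_{34}$, respectively, in $[-L,L]$. We remove $\kappa$ and $\kappa'$ by differencing. We then use the fact that $\gamma$ and $\gamma'$ vary independently with $\bq$.

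Put
\[
\cN=\lambda L^2,\qquad U=\lfloor LL_0^{1/2}T^{-1/4}\rfloor.
\]
By \eqref{eq:sizes}, $U\gtrapprox x^{1/20}$ and $U/L\lessapprox x^{3\sigma/4+\delta-1/8}\leq x^{-1/25}$. Thus $U\leq\lambda L$ and $\gamma U,\gamma'U\ll S$.

Shift $(\ell,\ell')$ by $(i,i')$ and average over $1\leq i,i'\leq U$. The operator norm of a matrix is at most its Schatten $4$-norm, so
\[
|Z|\leq U^{-2}\sum_{(\ell,\ell')\in\mathcal R}\Big(\sum_{i,i'}|\kappa(\ell+i)\kappa'(\ell'+i')|^2\Big)^{1/2}Y(\gamma\ell+\gamma'\ell')^{1/4}.
\]
Here $\mathcal R$ is the set of pairs with $|\ell|,|\ell'|\leq2L$ and $\gamma\ell+\gamma'\ell'\ll S$, and
\[
Y(s)=\sum_{i,j,i',j'\leq U}f(s+\gamma i+\gamma'i')\,\overline{f(s+\gamma j+\gamma'i')}\,\overline{f(s+\gamma i+\gamma'j')}\,f(s+\gamma j+\gamma'j')\geq0.
\]
Choose a Schwartz function $W_1\geq0$ such that $W_1\geq1$ on $[-2,2]$ and $\widehat{W_1}$ is supported in $[-1,1]$. We have $|\mathcal R|\lessapprox\cN$. So H\"older's inequality and \eqref{eq:counts} give
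\begin{equation}\label{eq:Z}
Z\lessapprox\frac{\cN^{3/4}}{U(g_{12}g_{34})^{1/4}}\Big(\sum_{\ell,\ell'}W_1\Big(\frac\ell L\Big)W_1\Big(\frac{\ell'}L\Big)Y(\gamma\ell+\gamma'\ell')\Big)^{1/4}.
\end{equation}

\begin{lemma}\label{lem:key}
The sum over $\ell,\ell'$ in \eqref{eq:Z} is bounded by a quantity $X(\bq)$, independent of $k$ and $k'$, such that
\[
\sum_\bq X(\bq)\lessapprox D^4U^4\cN\,\lambda^{-3/2}T^{1/4}L_0^{-3/2}.
\]
\end{lemma}

\begin{proof}
Fix a term of $Y$, and put $u=j-i$ and $u'=j'-i'$. This term has the form $f_1(s)=V_1(s/S)e(\Psi(s))$, where $V_1$ has bounded derivatives and $\Psi$ is a second difference of $-2\sqrt{ts}$. The support of $f_1$ lies in the interval on which all four arguments of $f$ are in $[S/2,2S]$. On that interval, the mean value theorem gives
\[
|\Psi^{(d)}(s)|\asymp_dFS^{-d}\quad(d\geq1),\qquad F=\frac{|uu'|N^2}{D^4S}\approx\frac{|uu'|T}{\cN}.
\]

Define $\mathcal D(y)=\sum_\ell W_1(\ell/L)e(\ell y)$. By Poisson summation, $\mathcal D(y)\ll L$, and $\mathcal D(y)=0$ unless $y$ is within $1/L$ of an integer. By Fourier inversion and \eqref{eq:osc}, the contribution of $f_1$ is, up to a negligible error,
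\begin{equation}\label{eq:maj}
\int\widehat{f_1}(y)\mathcal D(\gamma y)\mathcal D(\gamma'y)\,dy\ll\frac{S}{(1+F)^{1/2}}\int_{|y|\leq x^\eta(1+F)/S}|\mathcal D(\gamma y)\mathcal D(\gamma'y)|\,dy.
\end{equation}
The right side does not depend on $t$. Let $X(\bq)$ be the sum of these bounds over $i,j,i',j'$.

Fix $y$ in the range of integration. If $\mathcal D(\gamma y)\neq0$, then $|Ny-vq_1q_2|\leq4D^2/L$ for some integer $v$. By the divisor bound and \eqref{eq:sizes}, there are $\lessapprox D^2/L$ triples $(v,q_1,q_2)$ with $v\neq0$. The value $v=0$ occurs only if $y\ll D^2/(LN)\leq1/T$. The same reasoning applies to $\gamma'$ and $(q_3,q_4)$. Extending the sum to all $\bq\in\mathcal Q^4$, we obtain
\[
\sum_\bq|\mathcal D(\gamma y)\mathcal D(\gamma'y)|\lessapprox D^4\big(1+L^2\mathbf 1_{y\ll1/T}\big).
\]
So the sum of \eqref{eq:maj} over $\bq$ is $\lessapprox D^4\big((1+F)^{1/2}+\cN(1+F)^{-1/2}\big)$.

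We now sum over $i,j,i',j'$, treating the terms with $uu'=0$ separately. The result is
\[
\sum_\bq X(\bq)\lessapprox D^4U^4\cN\Big(\frac1U+\frac{UT^{1/2}}{\cN^{3/2}}+\frac{\cN^{1/2}}{UT^{1/2}}\Big).
\]
By the choice of $U$ and the bounds $L_0\ll L$ and $L_0\leq T^{1/2}$, each term in the parentheses is $\lessapprox\lambda^{-3/2}T^{1/4}L_0^{-3/2}$.
\end{proof}

For each $\bq$, there are $O(K^2/(g_{13}g_{24}))$ pairs $(k,k')$ with $\fS\not\equiv0$. So Lemma \ref{lem:S} and \eqref{eq:Z} give
\[
\Sigma_S\lessapprox\frac{K^2\cN^{3/4}}{D^6S^{1/2}U}\sum_\bq(g_{12}g_{34})^{3/4}X(\bq)^{1/4}.
\]
By H\"older's inequality, \eqref{eq:gcd}, and Lemma \ref{lem:key},
\[
\Sigma_S\lessapprox\frac{K^2\cN}{D^2S^{1/2}}\big(\lambda^{-3/2}T^{1/4}L_0^{-3/2}\big)^{1/4}\lessapprox\cE\lambda^{1/8}T^{1/16}L_0^{-3/8}.
\]
Since $\lambda\lessapprox1$, we conclude that
\[
\Sigma_S\lessapprox D^{21/4}T^{51/16}x^{-29/16}\lessapprox x^{(66\sigma+168\delta-7)/32}\leq x^{-2\eps},
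\]
by the second inequality in \eqref{eq:par}. This proves \eqref{eq:dual}, and Theorem \ref{thm:II} follows.\qed

\end{document}
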